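\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\del}{\partial}
\newcommand{\ad}{\mathop{\rm ad}\nolimits}
\newcommand{\dvol}{\mathop{\rm dvol}\nolimits}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\SU}{{\rm SU}}
\newcommand{\one}{{\bf 1}}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\mbox{\rule{1.2mm}{3mm}}\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title{An existence criterion for instantons\\
on four-manifolds of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which bundles over a complete Riemannian $4$-manifold of
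bounded geometry carry an instanton whose curvature is bounded and
uniformly non-flat. Positivity of the mean second Chern number along
F{\o}lner sequences is necessary. We prove that it is sufficient for
all large multiples of the charge, with an optimal bound for the
curvature. No multiple is needed on a class of non-compact manifolds
which contains the flat quotients of $\R^4$ and the K\"ahler surfaces
of non-negative scalar curvature. We also prove that every bundle
carries such an instanton if and only if the base space is
non-amenable.
\end{abstract}

\section{Introduction}

Let $(X,g)$ be an oriented Riemannian $4$-manifold, and let $G$ be a
compact connected Lie group with simple Lie algebra. A connection $A$
on a principal $G$-bundle over $X$ is called an instanton if the
self-dual part $F^+(A)$ of its curvature vanishes. We do not require
the energy $\int_X|F(A)|^2$ to be finite.

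If $X$ is compact, there are two general existence theorems. On a
K\"ahler surface, the Kobayashi-Hitchin correspondence produces an
instanton from any stable holomorphic bundle \cite{Donaldson-surface}.
For an arbitrary metric, Taubes \cite{Taubes82, Taubes84} proved that
an $\SU(2)$-bundle has an irreducible instanton if its second Chern
number is large.

The first theorem has been extended to non-compact K\"ahler manifolds
by Simpson \cite{Simpson} in the case of finite volume, and by
Mochizuki \cite{Mochizuki} for a class of spaces of infinite volume
which contains $T^2\times\R^2$ and $T^3\times\R$. These results start
from a holomorphic bundle with a metric whose mean curvature is
integrable. Mochizuki also points out that the role of the stability
condition is governed by the geometry at infinity, and that it can
disappear if the volume grows fast.

Much less is known about the second theorem in the non-compact case.
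There are gluing results for special ends; see \cite{Duncan-Hambleton}
for cylindrical ones. But Tsukamoto \cite{Tsukamoto-open} found a
complete manifold of bounded geometry on which every $\SU(2)$-instanton
of finite energy is flat. Hence a general theory has to allow infinite
energy, and the natural class is that of instantons with bounded
curvature. Such instantons were constructed on infinite connected sums
in \cite{Tsukamoto-gluing} and on $S^3\times\R$ in
\cite{Matsuo-Tsukamoto}. In both cases the linearized equation is
unobstructed by assumption or by the geometry.

In this paper we assume only that $X$ is connected, complete and of
bounded geometry. A bundle $P$ is called bounded if it is equipped with
a connection $A_0$ whose curvature is bounded with all its derivatives.
A connection $A$ on $P$ is called bounded if $A-A_0$ is bounded with
all its derivatives. It is called uniformly non-flat if its energy on
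the balls of some fixed radius has a positive lower bound. The second
Chern number is replaced by the {\em mean charge} $\nu(P)$, which is
the lower limit of the averages of the Chern-Weil form over F{\o}lner
sequences. If $X$ is non-amenable, i.e., if there is no F{\o}lner
sequence, then $\nu(P)=+\infty$. (See \S\ref{ss;base} and
\S\ref{ss;bundles}.) We set
\[
 \calR:=\tfrac13{\rm Sc}-2W^+\in{\rm End}(\Lambda^+),
\]
where ${\rm Sc}$ is the scalar curvature and $W^+$ is the self-dual
Weyl curvature.

\begin{thm}[Corollary \ref{cor;criterion}]
\label{thm;intro1}
Suppose that $G$ is simply connected. There exists $\sigma\geq 0$,
depending only on $(X,g)$ and $G$, such that the following holds for
any bounded $G$-bundle $P$.
\begin{itemize}
\item If $P$ has a uniformly non-flat bounded instanton, then
$\nu(P)>0$.
\item If $\nu(P)>\sigma$, then $P$ has a uniformly non-flat bounded
instanton, which is irreducible and unobstructed.
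\end{itemize}
If $X$ is non-compact and $\calR\geq0$, we can take $\sigma=0$, so that
$\nu(P)>0$ is necessary and sufficient.
\end{thm}

The last statement applies to $T^a\times\R^{4-a}$ $(0\leq a\leq3)$,
and to the ALE, ALF, ALG and ALH spaces. On non-amenable spaces the
numerical condition is empty, and this property characterizes them.

\begin{thm}[Corollary \ref{cor;amenable}]
\label{thm;intro2}
Every bounded $G$-bundle on $X$ has a uniformly non-flat bounded
instanton if and only if $X$ is non-amenable.
\end{thm}

For a general $X$, positivity is exactly the condition for large
multiples. The charge of a bundle can be changed by any class $c$ in
the uniformly finite homology $H_0^{\rm uf}(X)$ of Block and
Weinberger \cite{Block-Weinberger}. Let $P_0(c)$ denote the bundle so
obtained from the trivial bundle $P_0$.

\begin{thm}[Theorem \ref{thm;multiple}]
\label{thm;intro3}
The bundles $P_0(nc)$ have uniformly non-flat bounded instantons $A_n$
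for all large $n$ if and only if $\nu(P_0(c))>0$. In that case we can
achieve $\sup_X|F(A_n)|\leq C\sqrt n$.
\end{thm}

The order $\sqrt n$ is optimal on any amenable $X$. If $X$ is compact,
we recover the existence theorem of Taubes for large charge, together
with this pointwise bound.

\vspace{.1in}
Let us explain the proof. We use the grafting construction of Taubes
and his ansatz $A=B+d_B^*u$. We also use his idea of estimating
$|\nabla u|^2$ through the Laplacian of $|u|^2$ \cite{Taubes84}. The
difficulty is that the obstruction space can be infinite dimensional,
and the range of $d^+$ need not be closed. We do not solve an
obstruction equation. Instead, we graft at the points of a net an
instanton of scale $\lambda$ whose curvature on $S^4$ {\em vanishes at
the point at infinity}. The grafted instantons absorb a definite part
of any solution of the linearized equation, as small holes do in the
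problem of Rauch and Taylor \cite{Rauch-Taylor}. This creates a gap of
order $\lambda^2$, while the vanishing makes the error of order
$\lambda^3$. As in \cite{Mochizuki}, we solve Dirichlet problems on an
exhaustion, and the main point is a $C^0$-bound independent of the
domain. It follows from the maximum principle, with no condition on
the volume growth. Finally, a flow on the net distributes the given
charge to the grafting points.

Grafting many instantons in order to gain flexibility also appears in
Donaldson \cite{Donaldson-approximation} and Matsuo-Tsukamoto
\cite{Matsuo-Tsukamoto}. The relation between F{\o}lner sequences and
bounded flows is due to Block-Weinberger \cite{Block-Weinberger} and
Whyte \cite{Whyte}, who applied it to metrics of positive scalar
curvature.

\begin{rem}
Our results concern existence. We do not describe the moduli spaces,
and we do not determine the smallest $\sigma$ in general. The constant
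$\sigma$ cannot always be omitted, because a flat $4$-torus has no
$\SU(2)$-instanton of charge one {\rm\cite{Braam-vanBaal}}.
\end{rem}

\section{Existence criterion for bounded instantons}

\subsection{Assumption on the base space}
\label{ss;base}

Let $(X,g)$ be a connected oriented complete Riemannian $4$-manifold,
possibly compact. We assume that the injectivity radius is positive,
and that the curvature and all its covariant derivatives are bounded.
After multiplying $g$ by a constant, we may assume that the
injectivity radius is at least $10$. We set $\Delta:=d^*d$ on
functions.

Fix a maximal $1$-separated subset $\Gamma\subset X$. We take a
measurable partition $X=\bigsqcup_{\gamma\in\Gamma}Y_\gamma$ such that
$B(\gamma,1/2)\subset Y_\gamma\subset\overline{B}(\gamma,1)$, and we
set $Y_S:=\bigcup_{\gamma\in S}Y_\gamma$. We join two points of
$\Gamma$ by an edge if their distance is at most $3$. This gives a
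connected graph of bounded degree. For $S\subset\Gamma$, let $\del S$
denote the set of the edges with exactly one end in $S$. A sequence of
non-empty finite subsets $S_i$ is a {\em F{\o}lner sequence} if
$|\del S_i|/|S_i|\to0$. We say that $X$ is {\em amenable} if such a
sequence exists.

A {\em charge} is a bounded function $c:\Gamma\to\Z$. Two charges are
{\em equivalent} if their difference is the divergence of a bounded
integral flow on the edges. The group of the equivalence classes is
$H_0^{\rm uf}(X)$. We set $c(S):=\sum_{\gamma\in S}c(\gamma)$ and
\[
 \nu(c):=\inf_{\{S_i\}}\ \liminf_{i\to\infty}\frac{c(S_i)}{|S_i|}
 \in\R\cup\{+\infty\},
\]
where $\{S_i\}$ runs through the F{\o}lner sequences. It depends only
on the class of $c$.

\subsection{Bounded bundles and the mean charge}
\label{ss;bundles}

We fix a homomorphism $\SU(2)\to G$ which generates $\pi_3(G)=\Z$. We
normalize the invariant inner product so that the image of the basic
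instanton on $S^4$ has energy $1$. The Chern-Weil form is
\[
 w(A):=\bigl(|F^-(A)|^2-|F^+(A)|^2\bigr)\dvol.
\]
Let $(P,A_0)$ be a bounded bundle. An isomorphism of bounded bundles is
required to take bounded connections to bounded connections. We define
$\nu(P)$ in the same way as $\nu(c)$, with $\int_{Y_S}w(A_0)$ in place
of $c(S)$.

A {\em graft} of $P$ is a bounded bundle obtained as follows. Take
disjoint closed balls in $X$ whose radii lie in a compact subset of
$(0,1]$. Trivialize $P$ on each ball by radial parallel transport.
Remove the bundle over a smaller concentric ball, and glue it back by a
map $S^3\to G$. Extend $A_0$ from the complement of the balls to the
new bundle. All the data are required to be uniformly bounded in
$C^\infty$. Each ball has a degree in $\pi_3(G)=\Z$, with the sign for
which the basic instanton has degree $1$. The charge of the graft
assigns to $\gamma$ the sum of the degrees of the balls whose centers
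are in $Y_\gamma$.

\begin{lem}
\label{lem;graft}
\mbox{{}}
\begin{description}
\item[(i)] Grafts of $P$ with equivalent charges are isomorphic as
bounded bundles. We write $P(c)$ for a graft with charge $c$.
\item[(ii)] For any bounded connection $A$ on $P(c)$, there exists $C$
such that the following holds for any finite $S\subset\Gamma$:
\[
 \Bigl|\int_{Y_S}w(A)-\int_{Y_S}w(A_0)-c(S)\Bigr|\leq C|\del S|.
\]
In particular, $\nu(P)$ can be computed with any bounded connection,
and $\nu(P_0(c))=\nu(c)$.
\item[(iii)] If $G$ is simply connected, any bounded bundle is
isomorphic to some $P_0(c)$.
\end{description}
\end{lem}
\pf
We use the following remark. A uniformly Lipschitz family of
null-homotopic maps from a sphere to $G$ has uniformly Lipschitz
null-homotopies. Indeed, by the Arzel\`a-Ascoli theorem, each member is
joined by short geodesics to one of finitely many maps. The same holds
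for $C^\infty$-bounded families.

Suppose that two grafts agree outside a disjoint family of uniformly
embedded $4$-balls, and that they have the same total degree in each of
these balls. By the remark, they are isomorphic. Hence we may shrink
the balls of a graft, split them into balls of degree $\pm1$, and
create or cancel nearby pairs of opposite degrees. If two charges are
equivalent, the corresponding configurations differ by such operations
and by moving unit charges along paths of bounded length, where each
unit ball meets boundedly many paths. We divide the paths into finitely
many families of mutually distant paths, and treat one family at a
time. Each path is perturbed to an embedded arc at a definite distance
from the other charges. After shrinking the balls, we apply the first
observation to tubular neighbourhoods of the arcs. This proves (i).

Let $A_1$ be the reference connection of the graft. The form
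$w(A_1)-w(A_0)$ is supported in the balls, and its integral over each
ball is the degree. The form $w(A)-w(A_1)$ is the differential of a
bounded $3$-form. Take a $C^\infty$-bounded partition of unity
$\{\chi_\gamma\}$ subordinate to $\{B(\gamma,2)\}$, and set
$\chi_S:=\sum_{\gamma\in S}\chi_\gamma$. Both $d\chi_S$ and
$\chi_S-\one_{Y_S}$ are supported within a bounded distance of $\del S$.
We obtain (ii) by integrating against $\chi_S$.

For (iii), take a triangulation of $X$ of bounded valence whose
simplices are uniformly bi-Lipschitz to the standard ones
\cite{Attie}. Because $G$ is $2$-connected, the remark gives a uniformly
Lipschitz section over the $3$-skeleton. We extend it radially to the
complement of a small ball in each $4$-simplex, and we smooth it. This
presents the bundle as a graft of $P_0$.
\qed

\begin{df}
A bounded instanton $A$ is called uniformly non-flat if there exists
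$R>0$ such that $\inf_{x}\int_{B(x,R)}|F(A)|^2>0$. We say that $A$ has a
gap $\theta>0$ if
\[
 \|d_A\xi\|_{L^2}^2\geq\theta\|\xi\|^2_{L^2},
 \qquad
 \|d_A^*u\|_{L^2}^2\geq\theta\|u\|^2_{L^2}
\]
for all compactly supported $\xi\in\Omega^0(\ad P)$ and
$u\in\Omega^+(\ad P)$. We call $A$ good if it is uniformly non-flat and
has a gap.
\end{df}

The two inequalities are the uniform versions of irreducibility and
unobstructedness.

\subsection{Statements}

Let $(P,A_0)$ be any bounded bundle on $X$. The following two theorems
are proved in \S\ref{ss;proofs}.

\begin{thm}
\label{thm;main}
There exists $\sigma\geq0$ such that $P(c)$ has a good instanton
whenever $\nu(c)>\sigma$. If $X$ is non-compact, $\calR\geq0$ and
$F^+(A_0)=0$, then we can take $\sigma=0$.
\end{thm}

\begin{thm}
\label{thm;multiple}
The following conditions on a charge $c$ are equivalent.
\begin{description}
\item[(a)] $\nu(c)>0$.
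\item[(b)] $P_0(nc)$ has a uniformly non-flat bounded instanton for
some $n\geq1$.
\item[(c)] For any bounded bundle $P$ and all large $n$, the bundle
$P(nc)$ has a bounded instanton $A_n$ with a gap $C^{-1}\sqrt n$, such
that
\[
 \sup_X|\nabla_{A_n}^jF(A_n)|\leq C_jn^{(2+j)/4}\quad(j\geq0),
 \qquad
 \inf_{x\in X}\int_{B(x,Cn^{-1/4})}|F(A_n)|^2\geq C^{-1}.
\]
Here, $C$ and $C_j$ are independent of $n$.
\end{description}
\end{thm}

The converse direction is elementary.

\begin{lem}
\label{lem;necessary}
If $P$ has a uniformly non-flat bounded instanton $A$, then $\nu(P)>0$.
\end{lem}
\pf
We have $w(A)=|F(A)|^2\dvol$. The balls $B(\gamma,R)$ $(\gamma\in S)$
have bounded overlap, and all but $C|\del S|$ of them are contained in
$Y_S$. Hence $\int_{Y_S}w(A)\geq\epsilon|S|-C'|\del S|$ for some
$\epsilon>0$.
\qed

\begin{cor}
\label{cor;criterion}
Theorem {\rm\ref{thm;intro1}} holds, and the instantons can be chosen
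to be good.
\end{cor}
\pf
By Lemma \ref{lem;graft}, we have $P\simeq P_0(c)$ and $\nu(P)=\nu(c)$.
We apply Lemma \ref{lem;necessary}, and Theorem \ref{thm;main} for
$P_0$.
\qed

\begin{cor}
\label{cor;amenable}
The following conditions are equivalent:
(i) $X$ is non-amenable,
(ii) any bounded $G$-bundle has a good instanton,
(iii) the trivial bundle has a uniformly non-flat bounded instanton.
\end{cor}
\pf
If (i) holds, then $\nu(0)=+\infty$, and Theorem \ref{thm;main} applies
to $P(0)=P$. Clearly (ii) implies (iii). If $X$ is amenable, then
$\nu(P_0)=0$, and (iii) fails by Lemma \ref{lem;necessary}.
\qed

The analytic part of the theorems is the following proposition, which
is proved in \S\ref{ss;approximate}--\S\ref{ss;nonlinear}. We fix
bounds for the curvatures of $g$ and $A_0$ and for their derivatives.
All constants may depend on these bounds and on $G$, but not otherwise
on $(X,g,P,A_0)$. The same bounds hold for $t^2g$ $(t\geq1)$.

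\begin{prop}
\label{prop;gluing}
For any $D\geq1$, there exists $\kappa(D)>0$ with the following
property. Suppose that $\calR\geq-\kappa(D)$ and
$|F^+(A_0)|\leq\kappa(D)$. Let $Z,Z'\subset X$ be subsets satisfying
the following conditions.
\begin{itemize}
\item $Z$ is $1$-separated, and any point of $X$ is within distance $D$
of $Z$.
\item $Z'$ is $\delta$-separated for some $0<\delta\leq1$, and its
distance from $Z$ is at least $1/4$.
\end{itemize}
Then the graft of $P$ with degree $q$ at each point of $Z$ and degree
$1$ at each point of $Z'$ has a bounded instanton $A$. Here, $q$ is a
positive integer depending only on $G$. Moreover, $A$ has a gap
$\theta(D)$, and
\[
 |\nabla_A^jF(A)|\leq C_j(D,\delta),
 \qquad
 \int_{B(x,1)}|F(A)|^2\geq\theta(D)\quad(x\in Z).
\]
\end{prop}

\subsection{Approximate solutions}
\label{ss;approximate}

\subsubsection{An instanton with fast decay}

\begin{lem}
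\label{lem;model}
There exists a $G$-instanton $I$ on $\R^4$ of finite charge $q>0$ with
the following properties.
\begin{itemize}
\item The adjoint bundle has no non-zero parallel section on any ball.
\item In a gauge on $\{|y|\geq1\}$, we have $I=d+a$, where
$|\del^ja|=O(|y|^{-4-j})$ for $j\geq0$.
\end{itemize}
\end{lem}
\pf
Let $e_1,\ldots,e_4$ be the standard basis, and set
\[
 \phi(y):=1+\sum_{i=1}^4\bigl(|y-e_i|^{-2}+|y+e_i|^{-2}\bigr).
\]
The metric $\phi^2|dy|^2$ is conformally flat and scalar flat. Hence
its connection on the positive spinor bundle is anti-self-dual, and the
curvature is identified with the trace free Ricci tensor \cite{AHS}.
This is the 't Hooft solution, which extends to an $\SU(2)$-instanton
of charge $8$ on $S^4$. The Ricci tensor at $0$ is invariant under the
signed permutations of the coordinates, and hence it is a multiple of
the metric. Thus the curvature of the instanton vanishes at $0$.

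The holonomy group is $\SU(2)$, because $S^4$ has no non-zero harmonic
$2$-form. By analyticity, the same holds on any ball. We compose with a
principal homomorphism $\SU(2)\to G$, whose image fixes no non-zero
element of the Lie algebra \cite{Kostant}. We then rotate $S^4$ so that
the zero of the curvature is $\infty$. In the radial gauge at $\infty$,
the connection form vanishes to second order. This gives the decay in
the coordinate $y$.
\qed

\subsubsection{Grafting}

Let $0<\lambda<1/100$ be a small number, to be fixed depending only on
$D$. We shall take $\kappa(D):=\lambda^3$. In the rest of the proof,
$C$ denotes a constant which may depend on $D$, but not on $\lambda$ or
$\delta$. Let $r$ and $r'$ denote the distances from $Z$ and $Z'$,
respectively.

Let $I_\lambda=d+a_\lambda$ be the pull back of $I$ by
$y\mapsto y/\lambda$. We have
\[
 |\del^ja_\lambda|\leq C_j\lambda^3|y|^{-4-j}\quad(|y|\geq\lambda),
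 \qquad
 |F(I_\lambda)|\leq C\lambda^3(|y|+\lambda)^{-5}.
\]
Around each $x\in Z$, we use oriented normal coordinates and a radial
gauge. Then $A_0=d+\alpha$, where $|\alpha|\leq Cr$ and
$|\del\alpha|\leq C$. Fix smooth functions $\beta$ and $\chi$ such that
$\beta=0$ on $[0,2]$, $\beta=1$ on $[3,\infty)$, $\chi=1$ on $[0,1/20]$
and $\chi=0$ on $[1/10,\infty)$. We set $B:=I_\lambda$ on
$\{r\leq2\lambda\}$, and
\[
 B:=d+\beta(r/\lambda)\,\alpha+\chi(r)\,a_\lambda
 \qquad(\lambda\leq r\leq1/10).
\]
Around each point of $Z'$, we make the same construction with the basic
instanton of scale $\mu\ll\delta$, using $\beta(r'/\mu)$ and
$\chi(r'/\delta)$. Elsewhere we set $B:=A_0$. Then $B$ is a bounded
connection on the graft in Proposition \ref{prop;gluing}.

\begin{lem}
\label{lem;error}
We have
\[
 |F^+(B)|\leq\lambda^3+C\lambda^3(r+\lambda)^{-3}
 +C(\delta)\,\mu\,(r')^{-1}\one_{\{r'\leq\delta/10\}}.
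\]
\end{lem}
\pf
Near $x\in Z$, the curvature is the sum of the curvatures of
$\beta\alpha$ and $\chi a_\lambda$, and a cross term. The first is
$F(A_0)$ on $\{r\geq3\lambda\}$, and it is bounded on
$\{r\leq3\lambda\}$. The metric differs from the Euclidean one by
$O(r^2)$. Hence the self-dual part of the second is
$O(r^2|F(I_\lambda)|)$ on $\{r\leq1/20\}$, and it is $O(\lambda^3)$
elsewhere. The cross term is supported in $\{r\geq2\lambda\}$, and it is
$O(r\cdot\lambda^3r^{-4})$.

The basic instanton has connection form $O(\mu^2|y|^{-3})$ for
$|y|\geq\mu$, and curvature $O(\mu^2(|y|+\mu)^{-4})$. The same
computation bounds the additional error near $Z'$ by
$C(\delta)\mu^2(r'+\mu)^{-2}\leq C(\delta)\mu/r'$.
\qed

\subsection{Preliminary for $C^0$-bound}

\subsubsection{A norm defined by supersolutions}

We set $V:=\lambda^{-2}\one_{\{r<\lambda\}}$. For a function or a
section $f$, let $\|f\|_*$ be the infimum of the numbers $\tau>0$ for
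which there exists a locally Lipschitz function $h:X\to[0,\tau]$ such
that
\begin{equation}
\label{eq;super}
 \Delta h\geq|f|-\tau V
\end{equation}
as distributions. It is homogeneous, subadditive and monotone in $|f|$.
Because $2|f_1f_2|\leq sf_1^2+s^{-1}f_2^2$ for any $s>0$, we have
\begin{equation}
\label{eq;CS}
 \|f_1f_2\|_*\leq\|f_1^2\|_*^{1/2}\|f_2^2\|_*^{1/2}.
\end{equation}
For $x\in Z$, let $G_x$ be the Green operator of $\Delta$ on
$B(x,2\lambda)$ with the Dirichlet condition. We have
$G_x1\leq C\lambda^2$. By the maximum principle, (\ref{eq;super})
implies $G_x|f|\leq h+\tau G_xV$. Hence,
\begin{equation}
\label{eq;local}
 \sup G_x|f|\leq C\|f\|_*.
\end{equation}

\begin{lem}
\label{lem;barrier}
We have $\|(r+\lambda)^{-3}\|_*\leq C\lambda^{-2}$ and
$\|1\|_*\leq C\lambda^{-2}$.
\end{lem}
\pf
Let $r_x$ be the distance from $x$. By the Laplacian comparison
theorem, $-\Delta r_x\leq3/r_x+b$ holds as distributions, where $b$
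depends only on the curvature bound. Fix an integer $k\geq b(D+1)+2$,
and set
\[
 p(s):=\max(D+1-s,0)^k,\qquad
 m(s):=\frac{s}{\max(s,\lambda)^4},\qquad
 \zeta(s):=\int_s^\infty p\,m.
\]
We have $-p'-bp\geq\one_{[0,D]}$ and
$m'+3m/s=4\lambda^{-4}\one_{[0,\lambda)}$. Because $\zeta'\leq0$, we
obtain
\[
 -\Delta\,\zeta(r_x)\geq\zeta''(r_x)+(3/r_x+b)\zeta'(r_x)
 \geq m(r_x)\one_{\{r_x\leq D\}}-C\lambda^{-4}\one_{\{r_x<\lambda\}}.
\]
The sum $H:=\sum_{x\in Z}\zeta(r_x)$ has boundedly many non-zero terms
at each point, and hence $0\leq H\leq C\lambda^{-2}$. Because $r\leq D$
everywhere, $h:=\sup H-H$ satisfies
$\Delta h\geq(r+\lambda)^{-3}-C\lambda^{-2}V$. This proves the first
inequality. The second follows from it and $r\leq D$.
\qed

\begin{lem}
\label{lem;small}
If $\mu$ is sufficiently small, depending on $(D,\lambda,\delta)$, then
$\|F^+(B)\|_*\leq C\lambda$.
\end{lem}
\pf
The first two terms in Lemma \ref{lem;error} are estimated by Lemma
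\ref{lem;barrier}. The function $h:=\chi(r'/2\delta)(\delta-r')$ is
bounded and non-negative, and it satisfies
$\Delta h\geq(r')^{-1}\one_{\{r'\leq\delta/10\}}-C(\delta)$. Hence the
norm of the third term is at most $C(\delta)\mu(1+\|1\|_*)$.
\qed

We fix such a $\mu$ from now on.

\subsubsection{A strict maximum principle}

Let $\mathcal E$ denote either the adjoint bundle of the graft, or its
tensor product with $\Lambda^+$. Let $\nabla$ be the connection on
$\mathcal E$ induced by $B$.

\begin{lem}
\label{lem;strict}
There exists $\eta>0$ such that the following holds for all small
$\lambda$. If $x\in Z$, and if a section $u$ of $\mathcal E$ satisfies
$\nabla^*\nabla u=0$ on $B(x,2\lambda)$, then
\[
 \sup_{B(x,\lambda)}|u|\leq(1-\eta)\sup_{B(x,2\lambda)}|u|.
\]
\end{lem}
\pf
Otherwise, there is a sequence of solutions with $\lambda\to0$,
$\sup_{B(x,2\lambda)}|u|=1$ and $\sup_{B(x,\lambda)}|u|\to1$. After
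rescaling by $\lambda^{-1}$, the connection on the principal bundle is
exactly $I$, and the metrics converge to the Euclidean metric. By
interior estimates, a subsequence converges to a solution $u_\infty$ of
$\nabla_I^*\nabla_Iu_\infty=0$ on $\{|y|<2\}$, such that $|u_\infty|$
attains its maximum $1$ at an interior point. We have
$\Delta|u_\infty|^2=-2|\nabla_Iu_\infty|^2$. By the strong maximum
principle, $u_\infty$ is parallel. Because $\Lambda^+$ of $\R^4$ is
trivial as a bundle with connection, this contradicts Lemma
\ref{lem;model}.
\qed

\subsection{Dirichlet problems and $C^0$-bound}

We take an exhaustion of $X$ by compact domains $\Omega$ with smooth
boundary, such that each ball $\overline{B}(x,2\lambda)$ $(x\in Z)$ is
either contained in the interior of $\Omega$ or disjoint from $\Omega$.
If $X$ is compact, we take $\Omega=X$. From now on, $\lambda$ is assumed
to be sufficiently small.

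\begin{lem}
\label{lem;C0}
Let $u$ be a smooth section of $\mathcal E$ on $\Omega$ such that
$u_{|\del\Omega}=0$. Let $f\geq0$ be a bounded function on $X$ such that
the following holds on $\Omega$:
\[
 \langle\nabla^*\nabla u,u\rangle\leq f|u|,
 \qquad
 |\nabla^*\nabla u|\leq f+(\sup|\calR|)\,|u|.
\]
Then $\sup|u|\leq C\|f\|_*$, where $C$ is independent of $\Omega$.
\end{lem}
\pf
Set $M:=\sup|u|$. For $x\in Z\cap\Omega$, we write $u=u'+u''$ on
$B(x,2\lambda)$, where $\nabla^*\nabla u'=0$ and $u''$ vanishes on the
boundary. We have $|u'|\leq M$. By the Kato inequality and
(\ref{eq;local}),
\[
 |u''|\leq G_x|\nabla^*\nabla u|\leq C\|f\|_*+C\lambda^2M.
\]
By Lemma \ref{lem;strict}, we obtain
\begin{equation}
\label{eq;core}
 |u|\leq(1-\eta+C\lambda^2)M+C\|f\|_*
 \qquad\mbox{on }\Omega\cap\{r\leq\lambda\}.
\end{equation}
Let $(h,\tau)$ be as in (\ref{eq;super}). The first assumption gives
$\Delta|u|\leq f$. Hence $|u|-h$ is subharmonic on
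$\Omega\cap\{r>\lambda\}$. Each component of this set has non-empty
boundary, which is contained in $\del\Omega\cup\{r=\lambda\}$.
Therefore, $M$ is at most $\tau$ plus the right hand side of
(\ref{eq;core}). We obtain $(\eta-C\lambda^2)M\leq C\|f\|_*$.
\qed

We set $L:=d_B^+d_B^*$ on self-dual $2$-forms with values in the adjoint
bundle. Recall the Weitzenb\"ock formula \cite{Freed-Uhlenbeck}:
\begin{equation}
\label{eq;W}
 2Lu=\nabla^*\nabla u+\calR u+\{F^+(B),u\}.
\end{equation}
Here, $\{\cdot,\cdot\}$ is a universal bilinear map. We set
\[
 [u]:=\sup|u|+\bigl\||\nabla u|^2\bigr\|_*^{1/2}.
\]
By (\ref{eq;CS}), it satisfies the triangle inequality. Let $C_b^\infty$
denote the space of the sections which are bounded with all their
derivatives.

\begin{prop}
\label{prop;linear}
For any $v\in C_b^\infty$, there exists $u\in C_b^\infty$ such that
$Lu=v$ and $[u]\leq C\|v\|_*$.
\end{prop}
\pf
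Suppose that $Lu=v$ on $\Omega$ and $u_{|\del\Omega}=0$. By (\ref{eq;W})
and $\calR\geq-\lambda^3$, the assumptions of Lemma \ref{lem;C0} hold
for
\begin{equation}
\label{eq;f}
 f:=2|v|+\bigl(\lambda^3+C|F^+(B)|\bigr)\sup|u|.
\end{equation}
By Lemma \ref{lem;barrier} and Lemma \ref{lem;small}, we have
$\|f\|_*\leq2\|v\|_*+C\lambda\sup|u|$. Hence $\sup|u|\leq C\|v\|_*$. In
particular, the Dirichlet problem for $L$ has no kernel. Because its
index is $0$, it is solvable for any $v$. By interior estimates, a
subsequence of the solutions on the domains $\Omega$ converges to a
solution $u\in C_b^\infty$ on $X$ with the same bound.

For this $u$, set $M:=\sup|u|$, and define $f$ by (\ref{eq;f}). We have
\[
 \Delta\,\frac{M^2-|u|^2}{2}
 =|\nabla u|^2-\langle\nabla^*\nabla u,u\rangle
 \geq|\nabla u|^2-Mf.
\]
By adding $M$ times the inequality (\ref{eq;super}) for $f$, we obtain
\[
 \bigl\||\nabla u|^2\bigr\|_*\leq M^2/2+M\|f\|_*\leq C\|v\|_*^2.
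\]
Thus the proposition is proved.
\qed

\begin{lem}
\label{lem;Hardy}
For any bounded smooth function $W\geq0$ and any compactly supported
section $u$ of $\mathcal E$, we have
$\int W|u|^2\leq C\|W\|_*\int|\nabla u|^2$.
\end{lem}
\pf
By adding a small constant, we may assume $W>0$. Let $s\geq0$ be the
minimum of $\int|\nabla u|^2\big/\int W|u|^2$ on $\Omega$ under the
Dirichlet condition. A minimizer satisfies $\nabla^*\nabla u=sWu$. Lemma
\ref{lem;C0} with $f=sW\sup|u|$ gives $1\leq Cs\|W\|_*$.
\qed

\subsection{Proof of Proposition \ref{prop;gluing}}
\label{ss;nonlinear}

\subsubsection{Iteration and $C^1$-bound}

We set $Q(u):=(d_B^*u\wedge d_B^*u)^+$. The connection $B+d_B^*u$ is an
instanton if and only if
\begin{equation}
\label{eq;ASD}
 Lu=-F^+(B)-Q(u).
\end{equation}
By (\ref{eq;CS}), we have $\|Q(u)-Q(u')\|_*\leq C([u]+[u'])[u-u']$.

Set $u_0:=0$. By Proposition \ref{prop;linear}, we choose
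$u_k\in C_b^\infty$ inductively such that
\[
 Lu_1=-F^+(B),\qquad L(u_{k+1}-u_k)=Q(u_{k-1})-Q(u_k),
\]
with the estimates $[u_1]\leq C\lambda$ and
$[u_{k+1}-u_k]\leq C([u_k]+[u_{k-1}])[u_k-u_{k-1}]$. If $\lambda$ is
small, an induction gives
\begin{equation}
\label{eq;iteration}
 [u_{k+1}-u_k]\leq2^{-k}[u_1],\qquad[u_k]\leq2[u_1]\leq C\lambda.
\end{equation}
Hence $u_k$ converges uniformly to a section $u$. We also have
$Lu_{k+1}=-F^+(B)-Q(u_k)$.

Take $\rho>0$ so small that $g$ and $B$ are close to the flat ones in
$C^2$ on any ball of radius $\rho$, after rescaling the ball to unit
size. We also require $\rho^2\sup|F^+(B)|\leq\lambda$. We can choose
$\rho$ depending only on $(\lambda,\mu,\delta)$. By the interior gradient
estimate, there exists $C_0\geq1$, depending only on $G$, such that the
following holds for any section $v$:
\[
 \rho\sup|\nabla v|\leq C_0\bigl(\rho^2\sup|Lv|+\sup|v|\bigr),
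 \qquad|Q(v)|\leq C_0|\nabla v|^2.
\]
Hence the numbers $m_k:=\rho\sup|\nabla u_k|$ satisfy
$m_{k+1}\leq C_0^2m_k^2+C\lambda$. If $C\lambda\leq(4C_0^2)^{-1}$, we
obtain $m_k\leq(2C_0^2)^{-1}$ for all $k$.

Therefore, $Lu_k$ is uniformly bounded. By elliptic estimates, $u_k$ is
bounded in $C^{1,1/2}$, and it converges to $u$ in $C^1$ uniformly on
$X$. Thus $u$ solves (\ref{eq;ASD}). By the Schauder estimates,
$u\in C_b^\infty$, with bounds depending only on $(D,\lambda,\delta)$.
We obtain a bounded instanton
\[
 A:=B+b,\qquad b:=d_B^*u,\qquad\bigl\||b|^2\bigr\|_*\leq C\lambda^2.
\]
The last inequality follows from (\ref{eq;iteration}).

\subsubsection{The gap and the lower bound of the energy}

Let $v$ be a compactly supported section of $\mathcal E$. Lemma
\ref{lem;Hardy} with $W=|b|^2$ gives
$\|\nabla_Av-\nabla v\|_{L^2}\leq C\lambda\|\nabla v\|_{L^2}$. With $W=1$
it gives $\|v\|^2_{L^2}\leq C\lambda^{-2}\|\nabla v\|_{L^2}^2$. Hence,
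\[
 \|\nabla_Av\|^2_{L^2}\geq C^{-1}\lambda^2\|v\|_{L^2}^2.
\]
If $v$ is a self-dual form, the Weitzenb\"ock formula for $A$ gives
\[
 2\|d_A^*v\|_{L^2}^2\geq(C^{-1}\lambda^2-\lambda^3)\|v\|_{L^2}^2.
\]
Thus $A$ has a gap of order $\lambda^2$.

Let $x\in Z$. The kernel of $G_x$ with pole $x$ is at least
$C^{-1}\lambda^{-2}$ on $B(x,\lambda)$. By (\ref{eq;local}), we obtain
$\int_{B(x,\lambda)}|b|^2\leq C\lambda^4$. Let $\psi\geq0$ be a fixed
bump function on the unit ball, and set
$\varphi:=\psi(y/\lambda)F(I_\lambda)$. We have
$|\varphi|\leq C\lambda^{-2}$ and $|d_B^*\varphi|\leq C\lambda^{-3}$.
Hence,
\[
 \int\langle F(A),\varphi\rangle
 =\int\langle F(I_\lambda),\varphi\rangle
 +\int\langle b,d_B^*\varphi\rangle
 +\int\langle b\wedge b,\varphi\rangle
 \geq C^{-1}-C\lambda.
\]
Because $\|\varphi\|_{L^2}\leq C$, the energy of $A$ on $B(x,\lambda)$
has a positive lower bound.

All the smallness conditions on $\lambda$ depend only on $D$. We fix
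such a $\lambda$, and the proof of Proposition \ref{prop;gluing} is
completed.
\qed

\subsection{Proof of Theorem \ref{thm;main} and Theorem \ref{thm;multiple}}
\label{ss;proofs}

\subsubsection{Distribution of a charge}

The following is a form of the flow argument of
\cite{Block-Weinberger, Whyte}.

\begin{lem}
\label{lem;flow}
Let $c$ be a charge.
\begin{description}
\item[(i)] If $\nu(c)>\epsilon$, there exists an integer $K>0$ such that
$c(S)\geq\epsilon|S|-K|\del S|$ for any finite $S$.
\item[(ii)] Suppose that $c(S)\geq-K|\del S|$ for any finite $S$, where
$K$ is a positive integer. Then $c$ is equivalent to a charge $e$ such
that $0\leq e\leq\sup|c|+KN$, where $N$ is the maximal degree of
$\Gamma$.
\end{description}
\end{lem}
\pf
If (i) fails, there exist $S_i$ such that
$c(S_i)<\epsilon|S_i|-i|\del S_i|$. Because $c$ is bounded, $\{S_i\}$ is
a F{\o}lner sequence. It implies $\nu(c)\leq\epsilon$.

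For (ii), take a finite subset $T\subset\Gamma$. We give the capacity
$K$ in both directions to each edge which meets $T$, and we regard the
vertices outside $T$ as unlimited sources. By the integral max-flow
min-cut theorem, there exists an integral flow whose net inflow at each
$\gamma\in T$ is at least $-c(\gamma)$, provided that
$-c(S)\leq K|\del S|$ for all $S\subset T$. This is our assumption. We
let $T$ exhaust $\Gamma$, and take a subsequence along which the flow on
each edge is eventually constant. The sum of $c$ and the net inflow of
the limit is the desired $e$.
\qed

\begin{lem}
\label{lem;scale}
There exist $t_0,C_1\geq1$, depending on $(X,g,P,A_0)$, with the
following property. Let $t\geq t_0$, and let $e$ be a charge such that
$qC_1t^4\leq e\leq Mt^4$. Then $P(e)$ has a bounded instanton $A$ with a
gap $\theta(1)t^2$, such that
\[
 |\nabla_A^jF(A)|\leq C_j(M)\,t^{2+j},
 \qquad
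 \int_{B(x,2/t)}|F(A)|^2\geq\theta(1)\quad(x\in X).
\]
\end{lem}
\pf
With respect to $t^2g$, the norms of $\calR$ and $F^+(A_0)$ are
$O(t^{-2})$. We take $t_0\geq10$ so that they are at most $\kappa(1)$
for $t\geq t_0$. Let $Z$ be a maximal $1$-separated subset for $t^2g$.
By volume comparison, there exists $C_1$ such that $Y_\gamma$ contains at
most $C_1t^4$ points of $Z$, and the $g$-ball $B(\gamma,1/4)$ contains at
least $C_1^{-1}t^4$ points of $Z$.

The integer $e(\gamma)-q|Z\cap Y_\gamma|$ lies between $0$ and $Mt^4$.
We place this number of points on the spheres of $t^2g$-radius $1/4$
around the points of $Z\cap B(\gamma,1/4)$, with at most $MC_1+1$ points
on each sphere. These spheres are contained in $Y_\gamma$. We can arrange
that the resulting set $Z'$ is $\delta$-separated for $t^2g$, where
$\delta$ depends only on $M$. The graft associated with $(Z,Z')$ has
charge $e$. We apply Proposition \ref{prop;gluing} to $t^2g$ with $D=1$.
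The instanton equation and the energy are conformally invariant, and the
estimates follow by scaling back.
\qed

\subsubsection{Proof of Theorem \ref{thm;main}}

Let $\sigma$ be an integer such that $\sigma\geq qC_1t_0^4$. Suppose
$\nu(c)>\sigma$. By Lemma \ref{lem;flow}, $c-\sigma$ is equivalent to a
non-negative charge. Hence $c$ is equivalent to a charge $e\geq\sigma$.
The first claim follows from Lemma \ref{lem;scale} with $t=t_0$, and
Lemma \ref{lem;graft}.

Next, suppose that $X$ is non-compact, $\calR\geq0$, $F^+(A_0)=0$ and
$\nu(c)>0$. Take $0<\epsilon<\nu(c)$ and an integer $R\geq q/\epsilon$.
Let $Z\subset\Gamma$ be a maximal subset whose points have mutual graph
distances larger than $2R$. The graph balls of radius $R$ around the
points of $Z$ are disjoint. Each of them has at least $R$ vertices,
because $\Gamma$ is infinite and connected. If $S$ is finite and
$x\in Z\cap S$, then the ball around $x$ is contained in $S$, or it
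contains an edge of $\del S$. Hence $|Z\cap S|\leq|S|/R+|\del S|$. By
Lemma \ref{lem;flow} (i), we obtain
\[
 (c-q\one_Z)(S)\geq-(K+q)|\del S|.
\]
By Lemma \ref{lem;flow} (ii), $c$ is equivalent to $q\one_Z+e$ for a
charge $e\geq0$. We form a uniformly separated set $Z'$ by placing
$e(\gamma)$ points on the sphere of radius $1/4$ around each
$\gamma\in\Gamma$. Any point of $X$ is within distance $D:=6R+1$ of $Z$.
The conditions $\calR\geq-\kappa(D)$ and $|F^+(A_0)|\leq\kappa(D)$ hold
for any $D$ in this case. Hence Proposition \ref{prop;gluing} gives a
good instanton on $P(c)$.
\qed

\subsubsection{Proof of Theorem \ref{thm;multiple}}

Clearly (c) implies (b). By Lemma \ref{lem;necessary} and Lemma
\ref{lem;graft}, (b) implies (a). Suppose (a), and take
$0<\epsilon<\nu(c)$. By Lemma \ref{lem;flow} (i), we have
\[
 \bigl(nc-\lfloor\epsilon n\rfloor\bigr)(S)\geq-nK|\del S|.
\]
Hence $nc$ is equivalent to a charge $e_n$ such that
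$\lfloor\epsilon n\rfloor\leq e_n\leq Cn$. We set
$t:=(\epsilon n/2qC_1)^{1/4}$. For large $n$, Lemma \ref{lem;scale}
applies to $e_n$ with a constant $M$ independent of $n$. This gives (c).
\qed

\begin{rem}
Suppose that $X$ is amenable and $\nu(c)>0$. By applying Lemma
{\rm\ref{lem;graft} (ii)} to a F{\o}lner sequence, we obtain
$\sup|F(A)|^2\geq C^{-1}n-C$ for any bounded instanton $A$ on $P(nc)$.
Hence the order $\sqrt n$ in Theorem {\rm\ref{thm;multiple}} cannot be
improved.
\end{rem}

\section{Examples}

\subsection{Flat quotients and K\"ahler surfaces}

On a K\"ahler surface, the eigenvalues of $\calR$ are
$(0,{\rm Sc}/2,{\rm Sc}/2)$. An $\SU(r)$-instanton is the same as a
holomorphic bundle with a Hermitian-Einstein metric and trivialized flat
determinant. Corollary \ref{cor;criterion} gives the following.

\begin{cor}
Let $X$ be a non-compact complete K\"ahler surface of bounded geometry
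with ${\rm Sc}\geq0$. Let $E$ be a bounded $\SU(r)$-bundle with
$r\geq2$. Then $E$ has a uniformly non-flat bounded Hermitian-Einstein
connection if and only if $\nu(E)>0$.
\end{cor}

It applies to $\C^2/\Z^a$ for any discrete subgroup $\Z^a$
$(0\leq a\leq3)$, and to the hyperk\"ahler ALE, ALF, ALG and ALH spaces.
For example, on $T^3\times\R$ the condition means that there exist
$\epsilon,C>0$ such that
\[
 \int_{T^3\times[s_1,s_2]}w(A_0)\geq\epsilon(s_2-s_1)-C
 \qquad(s_1<s_2).
\]
The density $\epsilon$ can be arbitrarily small, and no periodicity in
the $\R$-direction is required.

\subsection{Non-amenable spaces}

The universal covering of a closed manifold is amenable if and only if
the fundamental group is amenable. Hence Corollary \ref{cor;amenable}
characterizes this property of a group by a differential equation.

\begin{cor}
Let $X$ be the universal covering of a closed oriented Riemannian
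$4$-manifold $M$. Then $\pi_1(M)$ is non-amenable if and only if there
exists an ${\mathfrak{su}}(2)$-valued $1$-form $a\in C_b^\infty$ on $X$
such that $(da+a\wedge a)^+=0$ and $d+a$ is uniformly non-flat.
\end{cor}

In the K\"ahler case, neither a holomorphic structure nor a decay
condition has to be given in advance.

\begin{cor}
Let $X$ be a non-amenable complete K\"ahler surface of bounded geometry.
Let $(E,h)$ be a Hermitian bundle of rank $r\geq2$ with a unitary
connection $A_0$ whose curvature is bounded with all its derivatives.
Suppose that $\Tr F(A_0)$ is of type $(1,1)$. Then $E$ has a holomorphic
structure for which $h$ is a Hermitian-Einstein metric, in the sense that
the trace free part of the mean curvature vanishes. Its Chern connection
differs from $A_0$ by a trace free $1$-form in $C_b^\infty$.
\end{cor}
\pf
We apply Corollary \ref{cor;amenable} to the associated
${\rm PU}(r)$-bundle. We obtain an ${\mathfrak{su}}(E)$-valued $1$-form
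$a\in C_b^\infty$ such that the trace free part of $F(A_0+a)$ is
anti-self-dual, i.e., primitive of type $(1,1)$. The trace is unchanged.
Hence $F(A_0+a)$ is of type $(1,1)$, and $A_0+a$ is the Chern connection
of the desired holomorphic structure.
\qed

\subsection{Closed manifolds and infinite connected sums}

If $X$ is compact, then $H_0^{\rm uf}(X)=\Z$, and $\nu(c)>0$ means that
the total charge is positive. Theorem \ref{thm;multiple} takes the
following form.

\begin{cor}
Let $X$ be a closed oriented Riemannian $4$-manifold. For all large $n$,
there exists an irreducible unobstructed $\SU(2)$-instanton of charge $n$
on $X$ such that $\sup|F|\leq C\sqrt n$. Its energy on any ball of radius
$Cn^{-1/4}$ is at least $C^{-1}$.
\end{cor}

The constant charge $1$ satisfies $\nu(1)>0$ on any $X$. Hence any
manifold as in \S\ref{ss;base} carries good instantons for any $G$. In
particular, this holds for the infinite connected sum of copies of
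$\C P^2$ in \cite{Tsukamoto-open}, which has no non-flat
$\SU(2)$-instanton of finite energy.

\end{document}
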